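\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bNE}{\operatorname{\overline{NE}}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\ratmap}{\dashrightarrow}

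\title[Extendable Fano varieties]{Nonrationality and birational Mori fiber structures of extendable Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a quasismooth terminal Fano variety of dimension at least $3$ is nonrational if its graded ring has a nontrivial extension of weight at least $2$.
In particular, every quasismooth terminal Fano weighted complete intersection of index one is nonrational, in every dimension and codimension, and so is every such variety defined by the Pfaffians of a $5 \times 5$ matrix.
For a complete intersection, the largest degree of an equation also constrains the fibers of every Mori fiber space birational to it.
The proofs lift birational maps to a variety of dimension one more by means of the minimal model program.
\end{abstract}

\maketitle

\section{Introduction}

Since the theorem of Iskovskikh and Manin \cite{IM} on quartic threefolds, the nonrationality of anticanonically embedded Fano varieties has mostly been proved by finding all of their birational Mori fiber structures.
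Corti, Pukhlikov and Reid \cite{CPR} and Cheltsov and Park \cite{CP} did this for the $95$ families of weighted hypersurfaces of dimension three.
Okada \cite{O1} began the same program for the $85$ families of codimension two.
There $19$ families have birationally rigid general members (see \cite{AZ,O2} for the removal of generality in $18$ of them), while the other $66$ have a second Mori fiber structure, whose maximal singularities must be studied in turn.
Pfaffian threefolds show the same difficulty \cite{BZ,AO}.

In higher dimension, the results that cover every member of a family mainly concern smooth varieties.
They include hypersurfaces of index one \cite{dF}, complete intersections of index one whose dimension is at least ten times their codimension \cite{Zh}, and $18$ families of weighted complete intersection fourfolds \cite{CHL}.
The last result uses the quantum cohomological invariants of \cite{KKPY}.

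We settle the rationality problem for the whole class, with no restriction on the dimension or the codimension and with no generality assumption.

\begin{Thm} \label{mainWCI}
Let $X$ be a well-formed and quasismooth Fano variety in a weighted projective space, with terminal singularities, $\mcO_X(-K_X) \cong \mcO_X(1)$ and $\dim X \ge 3$.
Suppose that $X$ is a complete intersection, or that it has codimension $3$ and is defined by the $4 \times 4$ Pfaffians of a skew-symmetric $5 \times 5$ matrix.
Then $X$ is not rational.
\end{Thm}

This follows from a criterion that does not refer to the shape of the equations.

\begin{Def} \label{def:ext}
Let $X$ be a Fano variety and $A$ a Weil divisor with $-K_X \sim \iota A$ for an integer $\iota \ge 1$.
Put $R = R(X,A) = \bigoplus_{m \ge 0} H^0(X, mA)$.
We call $(X,A)$ {\it quasismooth} if $\Spec R$ is smooth outside its vertex.
For an integer $e \ge 1$, an {\it extension of weight $e$} of $R$ is a nonnegatively graded algebra $\hat R$ together with a nonzerodivisor $y$ of degree $e\iota$ and a graded isomorphism $\hat R/(y) \cong R$.
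It is {\it trivial} if the homomorphism of graded algebras $\hat R \to R$ has a section, so that $\hat R \cong R[y]$.
\end{Def}

Thus a nontrivial extension realizes $X$ as an ample divisor with normal bundle $-eK_X$, in a way other than as the base of the cone over $X$.

\begin{Thm} \label{mainrat}
Let $(X,A)$ be a quasismooth Fano variety of dimension at least $3$ with terminal singularities.
If $R(X,A)$ has a nontrivial extension of some weight $e \ge 2$, then $X$ is not rational.
\end{Thm}

The statement fails for weight one, for fractional weights, and for canonical singularities (Example \ref{ex:sharp}).
The next theorem says that an extension passes to every birational Mori fiber structure.

\begin{Thm} \label{mainMfs}
In Theorem \ref{mainrat}, suppose also that $\iota = 1$ and that $R(X,A)$ is generated in degrees less than $e$.
Let $X' \to S$ be a Mori fiber space birational to $X$, where $S$ may be a point, and let $F$ be a general fiber.
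Then $R(F,-K_F)$ has a nontrivial extension of weight $e$.
In particular, it has no presentation whose relations all have degree less than $e$.
\end{Thm}

\begin{Cor} \label{maincor}
Let $X$ be a complete intersection as in Theorem \ref{mainWCI}, given by equations without linear terms, and let $d$ be the largest degree of an equation.
\begin{enumerate}
\item If $d \ge 3$, then $X$ is not birational to a conic bundle.
\item If $d \ge 7$, then $X$ is not birational to a fibration into rational surfaces.
\item For every $k$ there is a constant $d(k)$, independent of $\dim X$, such that for $d \ge d(k)$ no Mori fiber space birational to $X$ has general fiber of dimension at most $k$.
\item Two such complete intersections that are birational have the same $d$.
\end{enumerate}
\end{Cor}

The bounds in (1) and (2) are sharp (see Section \ref{sec:ex}).
We do not classify the Fano varieties birational to $X$, and we do not show that there are finitely many.

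Several ingredients have precedents.
The relation between extensions and deformations of negative weight is due to Pinkham \cite{Pi}, and the recognition of cones by a vector field vanishing along an ample divisor is due to Wahl \cite{Wahl}.
The use of the cone theorem to extend a contraction from an \emph{ample} divisor is classical; see \cite{BFL} and the survey \cite{BI}.
Proposition \ref{prop:nef} is in the spirit of Kawamata's study of the movable cone of Calabi--Yau varieties \cite{Ka}.
The new idea is to keep the normal bundle equal to $-eK$ on every birational model.
Ampleness is then lost, but the canonical class of the ambient variety remains proportional to the divisor, and this is enough to extend all extremal contractions.

\section{Notation and conventions}

The ground field is $\mbC$.
We follow \cite{KM} for singularities of pairs and \cite{IF} for weighted projective varieties.
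A Fano variety is a normal projective variety with terminal singularities and ample anticanonical divisor, of any Picard number.
The total space of a Mori fiber space is projective, $\mbQ$-factorial and terminal.
We write $N^1$ for the space of $\mbQ$-Cartier divisors modulo numerical equivalence $\equiv$, and MMP for minimal model program.
A divisor class and its transforms in an MMP are denoted by the same letter.
The log discrepancy of a divisor is one more than its discrepancy.

We fix integers $n \ge 3$ and $e \ge 2$, and we put
\[
t = 1 + \frac{1}{e}, \qquad \text{so that } 1 < t < 2.
\]

\section{Preliminaries}

\subsection{Results used}

Besides the cone and contraction theorems and the negativity lemma \cite[Lemma 3.39]{KM}, we use the following.

\begin{enumerate}
\item[(R1)] Flips of klt pairs exist. For a projective $\mbQ$-factorial klt pair whose boundary is big over the base, the MMP with scaling terminates. A klt variety has a small projective $\mbQ$-factorialization. See \cite[Corollaries 1.4.1--1.4.3]{BCHM}.
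\item[(R2)] If $D$ is a $\mbQ$-Cartier Weil divisor on a klt variety $P$, then $\mcO_P(D)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. If moreover $D - K_P$ is $f$-ample for a projective morphism $f$, then $R^i f_* \mcO_P(D) = 0$ for $i > 0$ (Kawamata--Viehweg).
\item[(R3)] If $(P,W)$ is plt and $W$ is reduced, then $W$ is normal. If $W$ is a klt Cartier divisor on a normal Gorenstein variety $P$, then $(P,W)$ is plt near $W$. Being plt passes up and down finite covers that are \'etale in codimension one. See \cite[5.20, 5.50, 5.51]{KM}.
\item[(R4)] If $P$ is normal and projective, $\Delta \ge 0$ and $-(K_P + \Delta)$ is ample, then the non-klt locus of $(P,\Delta)$ is connected \cite[Theorem 17.4]{K+}.
\item[(R5)] Birational smooth projective varieties are joined by blowups and blowdowns with smooth irreducible centers, through smooth projective varieties \cite{AKMW}.
\item[(R6)] The toric variety of a simplicial cone with primitive generators $v_i$ is terminal if and only if $\sum \lambda_i > 1$ for every nonzero lattice point $\sum \lambda_i v_i$ with $0 \le \lambda_i < 1$ \cite[Section 4]{Reid}.
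\end{enumerate}

\subsection{Ambient varieties}

\begin{Def} \label{def:amb}
Let $W$ be a projective $\mbQ$-factorial terminal variety of dimension $n$.
An {\it ambient variety} of $W$ is a normal projective variety $P$ containing $W$ as a $\mbQ$-Cartier prime divisor, such that
\begin{enumerate}
\item $eK_P + (e+1)W \sim 0$;
\item $(P,W)$ is plt, and $P$ is smooth at every codimension one point of $W$.
\end{enumerate}
It is {\it full} if $P$ is $\mbQ$-factorial and $N^1(P) \to N^1(W)$ is surjective.
\end{Def}

No positivity of $W$ is required.
By adjunction,
\[
K_P \equiv -tW, \qquad (K_P + W)|_W = K_W, \qquad W|_W \equiv -eK_W .
\]
A {\it modification away from $W$} is a crepant birational map between ambient varieties of $W$ that is an isomorphism between neighborhoods of $W$ and the identity on $W$.

\begin{Lem} \label{lem:smooth}
If $W$ is smooth, then any ambient variety $P$ is smooth along $W$.
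\end{Lem}

\begin{proof}
Let $r$ be the Cartier index of $W$ at $p \in W$, and take the associated local cyclic cover $\tilde P \to P$.
It has degree $r$ and a single point over $p$.
By (R3) the preimage $\tilde W$ of $W$ is normal.
The map $\tilde W \to W$ is \'etale in codimension one, so it is \'etale by purity.
Hence $r = 1$.
Thus $W$ is a smooth Cartier divisor, and $P$ is smooth at $p$.
\end{proof}

\begin{Def}
An ambient variety $P$ is {\it toric along $W$} if the following hold at every $p \in W$.
\begin{enumerate}
\item[(T1)] The analytic germ of $(P,W)$ at $p$ is $(\mbC^n \times \mbC, \mbC^n \times 0)/G_p$. Here $G_p$ is a finite diagonal subgroup of $\mathrm{GL}_n$ without reflections, and it acts on the last factor by $\det^e$.
\item[(T2)] $\Cl(W)$ surjects onto the analytic local class group $\Hom(G_p, \mbC^*)$.
\end{enumerate}
\end{Def}

By Lemma \ref{lem:smooth}, this is automatic when $W$ is smooth.

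\begin{Lem} \label{lem:proj}
Let $(X,A)$ be a quasismooth Fano variety of dimension $n$, and let $\hat R$ be an extension of weight $e$ of $R = R(X,A)$.
Then $P = \Proj \hat R$ is an ambient variety of $X$, and it is toric along $X$.
Every line bundle on $X$ extends to a neighborhood of $X$ in $P$.
\end{Lem}

\begin{proof}
Since $X$ is Fano, the cone $\Spec R$ is Gorenstein and canonical, with $\omega_R \cong R(-\iota)$.
Hence $\hat R$ is normal and Gorenstein with $\omega_{\hat R} \cong \hat R(-(e+1)\iota)$, and $(\Spec \hat R, \Spec R)$ is plt by (R3).
These properties hold first near the vertex, and then everywhere by the $\mbC^*$-action.

The action on $\Spec R$ is free in codimension one.
So is the action on $\Spec \hat R$, because an invariant divisor meets $(y = 0)$ in codimension at most one.
Therefore $\hat R = R(P, \hat A)$ for an ample Weil divisor $\hat A$, and
\[
K_P \sim -(e+1)\iota \hat A, \qquad X \sim e\iota \hat A .
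\]
Locally $P$ is the quotient of a slice of the action by a finite cyclic group, so $(P,X)$ is plt by (R3).

Since $\Spec \hat R$ is smooth along $\Spec R \setminus \{0\}$, the slices at points of $X$ are smooth.
We may take eigencoordinates $x_1, \dots, x_n, y$ for the stabilizer $\mu_r$.
A generator of $\omega_R$ has degree $\iota$, so $\mu_r$ acts on $dx_1 \wedge \dots \wedge dx_n$ with weight $\iota$.
It acts on $y$ with weight $e\iota$.
This gives (T1) and the rest of Definition \ref{def:amb}.
The class $A$ generates each local class group, which gives (T2).

The obstructions to extending a line bundle from $X$ to the formal completion of $P$ along $X$ lie in the groups $H^2(X, \mcO_X(-je\iota A))$ with $j \ge 1$.
They vanish because $R$ is Cohen--Macaulay of dimension at least $4$.
Now $P$ is Cohen--Macaulay of dimension at least $4$, and a multiple of $X$ is an ample Cartier divisor.
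So a line bundle on the completion comes from a neighborhood of $X$, by \cite[Expos\'e XII, Corollaire 3.4]{SGA2}.
\end{proof}

\subsection{Structure of the proof}

In Section \ref{sec:blowup} we lift blowups of $W$ to weighted blowups of $P$.
Starting from Lemma \ref{lem:proj}, this produces a full ambient variety of a resolution of $X$.
In Section \ref{sec:contr} we lift every $K_W$-negative extremal contraction and every flip.
These two sections together give a full ambient variety of each Mori fiber space birational to $X$.

In Section \ref{sec:rat} we show that the ambient variety obtained for $\mbP^n$ has an Euler vector field, and that this vector field can be carried back to $\Proj \hat R$, where it trivializes the extension.
This proves Theorem \ref{mainrat}.
Theorem \ref{mainMfs} is proved in Section \ref{sec:Mfs} by following the singularities of $P \setminus W$.
Theorem \ref{mainWCI} and Corollary \ref{maincor} are deduced in Section \ref{sec:ex}.

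\section{Lifting of blowups} \label{sec:blowup}

Let $P$ be an ambient variety of $W$ that is toric along $W$.
We write $x_1, \dots, x_n, y$ for the coordinates of a chart as in (T1), and $|u| = \sum u_j$ for $u \in \mbQ^n$.

\subsection{Choice of a center and weights}

In two situations we specify a subvariety $Z \subset W$, a rational number $a > 0$ and, in each chart along $Z$, a vector $w \in \mbQ^n_{\ge 0}$ with $|w| = 1 + a$.
Locally $Z$ will be defined in $W$ by the $x_j$ with $w_j > 0$.

\smallskip
\emph{Case 1: $W$ is smooth.}
Let $Z$ be any smooth irreducible subvariety of codimension $r \ge 2$.
Take $w = (1, \dots, 1, 0, \dots, 0)$ with $r$ ones, and $a = r - 1$.

\smallskip
\emph{Case 2: $W$ is singular.}
Write $g \in G_p$ as $\operatorname{diag}(\exp 2\pi \sqrt{-1}\, w_j(g))$ with $0 \le w_j(g) < 1$.
By (R6), $|w(g)| > 1$ for $g \ne 1$.
Among all points $p$ and all $g \in G_p \setminus \{1\}$, choose one with $|w(g)| = 1 + a$ minimal.

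An element of $G_q$ defines a character of $\Cl(W)$, and by (T2) it is determined by this character.
Consider the set of points $q \in W$ such that $G_q$ contains an element with the same character as $g$.
We denote that element by $g$ as well.
This set is closed, and in the chart at $q$ it is the image of the fixed space of $g$.
Let $Z$ be its connected component through $p$, and put $w = w(g)$.
Then $Z$ is irreducible of codimension at least $2$ in $W$, and $|w| = 1 + a$ along $Z$.

\smallskip
In both cases give $x_j$ the weight $w_j$, and give $y$ the weight $ea$.
The ideals $I_k \subset \mcO_P$ of functions of weight at least $k$ do not depend on the chart.
Indeed, $y$ is determined up to a unit.
In Case 1, a function vanishing on $Z$ has weight at least $1$.
In Case 2, $g$ acts on a monomial of weight $b$ by $\exp(2\pi\sqrt{-1}\, b)$.
So every monomial in a new coordinate $x'_j$ has nonnegative weight congruent to $w_j$ modulo $\mbZ$, and hence has weight at least $w_j$.

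The $I_k$ are therefore coherent ideals cosupported on $Z$, and they are algebraic by GAGA.
Let $\varphi \colon P' \to P$ be the blowup of $I_k$ for sufficiently divisible $k$, and let $W'$ be the strict transform of $W$.

\subsection{The weighted blowup}

\begin{Prop} \label{prop:blowup}
The following assertions hold.
\begin{enumerate}
\item The exceptional locus of $\varphi$ is a $\mbQ$-Cartier prime divisor $\hat E$, and $\hat E \cap W'$ is the unique exceptional divisor of $W' \to W$.
\item $W'$ is terminal, and $P'$ is an ambient variety of $W'$ that is toric along $W'$. If $P$ is full, so is $P'$.
\item $P'$ is terminal at every point of $\hat E \setminus W'$.
\item In Case 1, $W'$ is the blowup of $W$ along $Z$. In Case 2, the group at a point of $W'$ over $q \in Z$ has smaller order than $G_q$.
\end{enumerate}
\end{Prop}

\begin{proof}
In the chart at $q \in Z$, the varieties $W$ and $P$ are the toric varieties of the positive orthants in the lattices
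\[
N = \mbZ^n + \sum_{h \in G_q} \mbZ\, w(h), \qquad
\hat N = \{ (u,m) \mid u \in N, \ m \in e|u| + \mbZ \}.
\]
Let $\epsilon_1, \dots, \epsilon_n, \epsilon_y$ be the coordinate vectors.
The vector $w$ is primitive in $N$; in Case 2 this follows from the minimality of $a$.
The maps $P' \to P$ and $W' \to W$ are the star subdivisions at $\hat w = (w, ea)$ and at $w$.
This gives (1), and shows that $(P',W')$ is plt.
The maximal cones of $W'$ are $\langle w, \epsilon_i \ (i \ne j) \rangle$ for $w_j > 0$, and their indices are $w_j |G_q|$.
This gives (4).

The log discrepancy function of the pair $(P, tW)$ on $\hat N$ is
\[
\ell(u,m) = |u| + m - tm = |u| - m/e .
\]
We have $\ell(\hat w) = 1$, so $K_{P'} + tW' = \varphi^*(K_P + tW)$.
Hence $eK_{P'} + (e+1)W' \sim 0$.

The function $e\ell$ is integral on $\hat N$.
It takes the value $e$ on $\hat w$ and on each $\epsilon_i$, and the value $-1$ on $\epsilon_y$.
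This says that in the chart of the cone $\langle \hat w, \epsilon_i \ (i \ne j), \epsilon_y \rangle$ the group acts on the last coordinate by $\det^e$, which is (T1).
The class group of the preimage of the chart in $W'$ is generated by the exceptional divisor together with lifts of the local classes at $q$.
This gives (T2).

The cones of $P'$ not containing $\epsilon_y$ are the faces of $\langle \hat w, \epsilon_1, \dots, \epsilon_n \rangle$.
By (R6), both (3) and the terminality of $W'$ follow once we show that
\[
\lambda + \sum \mu_i > 1 \quad \text{whenever} \quad 0 \ne u = \lambda w + \sum \mu_i \epsilon_i \in N, \quad 0 \le \lambda, \mu_i < 1 .
\]
If $u \notin \mbZ^n$, then the fractional part of $u$ is $w(h)$ for some $h \ne 1$, so $|u| \ge 1 + a$.
If $u \in \mbZ^n$, then $\lambda > 0$, so $u_j \ge 1 \ge w_j$ whenever $w_j > 0$, and again $|u| \ge 1 + a$.
In both cases
\[
\lambda + \sum \mu_i = |u| - \lambda a \ge 1 + (1 - \lambda) a > 1 .
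\]
Finally, fullness is preserved by (1).
\end{proof}

\begin{Thm} \label{thm:res}
Let $X \subset P$ be as in Lemma \ref{lem:proj}.
There are a resolution $W \to X$ and a full ambient variety $P_W$ of $W$, obtained from $P$ by blowups as in Proposition \ref{prop:blowup} followed by a small modification away from $W$.
\end{Thm}

\begin{proof}
Apply Case 2 repeatedly.
Let $c_k$ be the number of connected components of the set of points $q$ with $|G_q| = k$.
The center $Z$ is a union of such components.
If $k$ is the largest order occurring on $Z$, then the blowup decreases $c_k$ and leaves $c_{k'}$ unchanged for $k' > k$.
So we reach a smooth $W$ after finitely many steps.

Take a small $\mbQ$-factorialization of its ambient variety.
It is an isomorphism near $W$, by Lemma \ref{lem:smooth}.
The space $N^1(W)$ is spanned by pullbacks of line bundles on $X$ and of the exceptional divisors of the successive steps.
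Up to multiples these extend to a neighborhood of $W$, by Lemma \ref{lem:proj} and Proposition \ref{prop:blowup}(1).
They therefore extend to Weil divisors on $P_W$, which are $\mbQ$-Cartier.
\end{proof}

\section{Lifting of extremal contractions} \label{sec:contr}

In this section $P$ is a full ambient variety of $W$.
A class $\gamma \in \bNE(P)$ is $K_P$-negative, or equivalently $(K_P + W)$-negative, exactly when $W \cdot \gamma > 0$.

\subsection{Extremal rays of the ambient variety}

\begin{Lem} \label{lem:ray}
Let $\gamma$ be an extremal ray of $\bNE(P)$ with $W \cdot \gamma > 0$, and let $f \colon P \to Q$ be its contraction.
Put $Z = f(W)$ and $\pi = f|_W$.
Then $\pi_* \mcO_W = \mcO_Z$, and the following hold.
\begin{enumerate}
\item If $f$ is of fiber type, then $Z = Q$ and $\dim Z < n$.
\item If $f$ contracts a divisor $\hat E$, then $\hat E \cap W$ is a nonempty divisor on $W$, and all of its components are contracted by $\pi$.
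\item Suppose that $f$ is small, with flip $f^+ \colon P^+ \to Q$, and let $W^+$ be the strict transform of $W$. Then $\Exc(f^+)$ is contained in $W^+$ and has codimension at least $2$ in it. The morphism $W^+ \to Z$ is small, $K_{W^+}$ is ample over $Z$, and $K_Z$ is not $\mbQ$-Cartier.
\end{enumerate}
In particular $\pi$ is not an isomorphism, so $\gamma$ is spanned by a curve in $W$.
\end{Lem}

\begin{proof}
The divisor $-W - K_P \equiv W/e$ is $f$-ample.
So $R^1 f_* \mcO_P(-W) = 0$, and $\mcO_Q \to \pi_* \mcO_W$ is surjective.

(1) Since $W$ is $f$-ample, $Z = Q$.
If $\dim Q = n$, then $\pi$ is birational, and a general fiber $C \cong \mbP^1$ of $f$ satisfies $W \cdot C = 1$.
Then $2 = -K_P \cdot C = t$, which is false.

(2) The intersection is nonempty because $W$ is $f$-ample, and it is a divisor because $\hat E$ is $\mbQ$-Cartier.
Suppose that a component $\Gamma$ is not contracted.
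Then $f(\hat E) = f(\Gamma)$ has dimension $n - 1$.
Let $T \subset P$ be the preimage of the intersection of $n - 1$ general very ample divisors on $Q$.
It is a normal surface.
It contains an $f$-exceptional curve $C \not\subset W$ through a general point of $\Gamma$.
Since $P$ is smooth at that point, $W \cdot C \ge 1$.
Hence
\[
K_T \cdot C = K_P \cdot C \le -t < -1 .
\]
The strict transform $\tilde C$ on the minimal resolution $\tilde T$ then satisfies $K_{\tilde T} \cdot \tilde C < -1$ and $\tilde C^2 \le -1$.
This contradicts adjunction.

(3) The divisor $-W^+$ is $f^+$-ample, so $\Exc(f^+) \subset W^+$.
The pair $(P^+, W^+)$ is plt, so $W^+$ is normal, and $(K_{P^+} + W^+)|_{W^+} = K_{W^+} + B$ with $B \ge 0$.
On a common log resolution, with maps $p$ to $P$ and $q$ to $P^+$, write
\[
p^*(K_P + W) = q^*(K_{P^+} + W^+) + E .
\]
Here $-E$ is nef over $Q$, and it is not numerically trivial on any fiber over $f(\Exc f) = f^+(\Exc f^+)$.
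By the negativity lemma, $E$ is effective and its support contains all of these fibers.

Suppose that $\Exc(f^+)$ contains a prime divisor $\Gamma$ of $W^+$.
Restricting the displayed equality to the strict transform of $W$ gives the inequality of discrepancies
\[
a(\Gamma, W) < a(\Gamma, W^+, B) \le 0 .
\]
This is impossible since $W$ is terminal.
So $\Exc(f^+)$ has codimension at least $2$ in $W^+$, and $B = 0$.
Thus $W^+ \to Z$ is small and $K_{W^+}$ is ample over $Z$.
As $\Exc(f^+)$ is nonempty, $K_Z$ cannot be $\mbQ$-Cartier.
\end{proof}

\begin{Lem} \label{lem:addW}
Let $L$ be a nef class on $P$ and let $c \in \mbQ$.
If $(L + cW)|_W$ is nef, then $L + cW$ is nef.
\end{Lem}

\begin{proof}
For $c \ge 0$, consider separately the curves in $W$ and the other curves.
For $c < 0$, the class $L + cW$ is nonnegative on $\bNE(P)_{K_P \ge 0}$, where $W \le 0$.
It is nonnegative on the $K_P$-negative extremal rays, because they are spanned by curves in $W$.
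The cone theorem completes the proof.
\end{proof}

\subsection{Lifting ample classes}

The next proposition replaces the ampleness of $W$.

\begin{Prop} \label{prop:nef}
Let $H$ be an ample class on $W$.
There is a modification $P \ratmap P'$ away from $W$, with $P'$ full, such that $H$ is the restriction of a nef class on $P'$.
\end{Prop}

\begin{proof}
Choose an ample class $L_0$ on $P$ so small that $2H - L_0|_W$ is ample.
Let $L_1 \in N^1(P)$ restrict to $2H - L_0|_W$, and put $L_s = (1-s)L_0 + sL_1$.
Then $L_{1/2}|_W = H$.
Fix a rational number $\varepsilon > 0$ such that
\begin{equation} \label{eq:ample}
(L_s - cW)|_W \text{ is ample for all } 0 \le s \le 1 \text{ and } 0 \le c \le \varepsilon .
\end{equation}

\emph{Claim.
Let $0 \le s < \sigma \le 1$ be rational, and suppose that $L_\sigma$ is big.
Then there is a modification $P \ratmap P'$ away from $W$, with $P'$ full, such that $L_s$ is nef on $P'$ and $\vol_P(L_s) = \vol_{P'}(L_s)$.}

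\smallskip
Choose a rational $\delta > 0$ and an effective $\Theta \equiv \delta L_\sigma$ with $(P, \Theta)$ klt.
Choose $0 = s_0 < s_1 < \dots < s_l = s$ such that
\[
s_{k+1} = \frac{\mu_k s_k + \delta\sigma}{\mu_k + \delta} \quad \text{with rational } \mu_k \ge t/\varepsilon .
\]
This is possible because $\mu_k = t/\varepsilon$ multiplies the distance to $\sigma$ by a fixed factor less than $1$, and larger values of $\mu_k$ give all shorter rational steps.
We construct full ambient varieties $P_0 = P, P_1, \dots, P_l$ such that $L_{s_k}$ is nef on $P_k$, the divisor $\Theta$ is big on $P_k$, and $(P_k, \Theta)$ is klt.

Given $P_k$, there is a big divisor $\Delta \equiv \Theta + \mu_k L_{s_k}$ with $(P_k, \Delta)$ klt, since $\Theta$ is big and $L_{s_k}$ is nef.
Run an MMP with scaling for
\[
D = K_{P_k} + \Delta \equiv (\mu_k + \delta) L_{s_{k+1}} - tW .
\]
By \eqref{eq:ample}, $D|_W$ is ample.
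So a $D$-negative extremal ray $\gamma$ contains no curve of $W$, which gives $W \cdot \gamma \ge 0$.
By Lemma \ref{lem:ray}, $W \cdot \gamma = 0$.
Hence the curves in $\gamma$ are disjoint from $W$, and $K \cdot \gamma = 0$.
The corresponding step is therefore birational, and it is a modification away from $W$ whose result is again full.
The same argument applies to every later step.
By (R1) the MMP ends with a full ambient variety $P_{k+1}$ on which $D$ is nef.
By Lemma \ref{lem:addW}, $L_{s_{k+1}}$ is nef on $P_{k+1}$.

Let $p$ and $q$ be the maps from a common resolution to $P_k$ and $P_{k+1}$.
For a class $L$ on $P_k$, let $E(L) = p^*L - q^*L$.
This is a $q$-exceptional divisor depending linearly on $L$.
We have $E(K) = E(W) = 0$ and $E(D) \ge 0$, so $E(L_{s_{k+1}}) \ge 0$.
Since $L_{s_k}$ is nef on $P_k$, the negativity lemma gives $E(L_{s_k}) \le 0$.
By linearity,
\[
E(L_u) \ge 0 \quad \text{for all } u \ge s_{k+1} .
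\]
Taking $u = \sigma$ shows that $(P_{k+1}, \Theta)$ is klt, and $\Theta$ remains big.
Taking $u = s$ shows that the volume of $L_s$ is unchanged.
This proves the Claim, with $P' = P_l$.

\smallskip
In the situation of the Claim, $L_s - \varepsilon W$ is also nef on $P'$, by \eqref{eq:ample} and Lemma \ref{lem:addW}.
Computing on $P'$, we obtain
\[
\vol_P(L_s) = L_s^{n+1} \ge \varepsilon\, L_s^n \cdot W \ge \varepsilon \min_{0 \le u \le 1} (L_u|_W)^n > 0 .
\]
Let $\sigma^*$ be the supremum of the $\sigma \in [0,1]$ for which $L_\sigma$ is big.
The above bound holds for all rational $s \in [0, \sigma^*)$.
By continuity of the volume, $L_{\sigma^*}$ is big.
Since bigness is an open condition, $\sigma^* = 1$.
Now apply the Claim with $\sigma = 1$ and $s = 1/2$.
\end{proof}

\subsection{Lifting a step of the minimal model program}

\begin{Thm} \label{thm:lift}
Let $\pi \colon W \to Z$ be the contraction of a $K_W$-negative extremal ray.
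After a modification of $P$ away from $W$ that keeps it full, there is a $K_P$-negative extremal contraction $f \colon P \to Q$ with $f|_W = \pi$.
Moreover:
\begin{enumerate}
\item If $\pi$ is of fiber type, then $Q = Z$.
\item If $\pi$ is divisorial, respectively flipping, then so is $f$. Let $W'$ and $P'$ be the results of the two divisorial contractions, respectively of the two flips. Then $P'$ is a full ambient variety of $W'$, and $P' \setminus W'$ is isomorphic to an open subset of $P \setminus W$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $D$ be the pullback of a sufficiently ample divisor on $Z$, so that $D - K_W$ is ample.
By Proposition \ref{prop:nef} we may assume that $D - K_W \equiv L|_W$ with $L$ nef.
The class $M = L - W/e$ restricts to $D$, so it is nef by Lemma \ref{lem:addW}.

A curve $C$ contracted by $\pi$ has $M \cdot C = 0$ and $K_P \cdot C < 0$.
By the cone theorem, there is a $K_P$-negative extremal ray $\gamma$ of $\bNE(P)$ with $M \cdot \gamma = 0$.
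By Lemma \ref{lem:ray}, $\gamma$ is spanned by a curve in $W$.
Any such curve has $D$-degree zero, so it is contracted by $\pi$.
All curves contracted by $\pi$ are numerically proportional.
Hence the contraction $f$ of $\gamma$ contracts the same curves of $W$ as $\pi$ does.
By Lemma \ref{lem:ray}, $f|_W = \pi$, the two contractions have the same type, and in the flipping case $W^+$ is the flip of $W$.
In particular (1) holds.

In (2), the step is $(K_P + W)$-negative, so $(P',W')$ is plt and $P'$ is $\mbQ$-factorial.
The relation $eK_{P'} + (e+1)W' \sim 0$ follows by pushforward.
The map $P' \ratmap P$ is an open immersion outside the set $f(\hat E) = f(\hat E \cap W)$ in the divisorial case, and outside $\Exc(f^+)$ in the flipping case.
By Lemma \ref{lem:ray}, this set is contained in $W'$ and has codimension at least $2$ in it.
This proves the last assertion and the smoothness of $P'$ at the codimension one points of $W'$.

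It remains to check that $N^1(P') \to N^1(W')$ is surjective.
In the divisorial case, the pullback to $W$ of a class on $W'$ extends to a class on $P$.
That class is trivial on $\gamma$, so it descends to $P'$.
In the flipping case, $P \ratmap P'$ is an isomorphism at the codimension one points of both $W$ and $W'$, so restriction commutes with strict transform.
\end{proof}

\section{Exclusion of projective space} \label{sec:rat}

Let $P$ be an ambient variety of $W$, and let $\mcT = T_P(-\log W)$ be the reflexive sheaf of vector fields tangent to $W$.
Where $P$ and $W$ are smooth there is an exact sequence
\begin{equation} \label{eq:atiyah}
0 \to \mcO_W \to \mcT|_W \to T_W \to 0,
\end{equation}
in which $1 \in \mcO_W$ maps to $y\,\partial/\partial y$ for a local equation $y$ of $W$.

\begin{Def}
We call $P$ {\it conical} if it has a rational vector field $\eta$ such that no polar divisor of $\eta$ meets $W$, and such that at the generic point of $W$ it is a section of $\mcT$ restricting to $1 \in \mcO_W$.
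\end{Def}

This property depends only on a neighborhood of $W$, so it is unaffected by modifications away from $W$.

\begin{Lem} \label{lem:Pn}
Every full ambient variety of $W = \mbP^n$ is conical.
\end{Lem}

\begin{proof}
Apply Theorem \ref{thm:lift} to the contraction of $\mbP^n$ to a point.
We may then assume that $W$ is ample, and it is Cartier by Lemma \ref{lem:smooth}.
Since $\mcT$ is reflexive, $H^1(P, \mcT(-jW)) = 0$ for $j \gg 0$, by the lemma of Enriques--Severi--Zariski.
Since $n \ge 3$, the sequence \eqref{eq:atiyah} gives $H^1(W, \mcT(-jW)|_W) = 0$ for all $j$.
By descending induction, $H^1(P, \mcT(-W)) = 0$.
So the section $1$ of $\mcT|_W$ lifts to $P$.
\end{proof}

\begin{Lem} \label{lem:back}
\begin{enumerate}
\item In Proposition \ref{prop:blowup}, if $P'$ is conical, then so is $P$.
\item In Theorem \ref{thm:lift}, suppose that $\pi$ is the blowup of a smooth variety $Z$ along a smooth irreducible center of codimension $r \ge 2$. If $Q$ is conical, then so is $P$.
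\end{enumerate}
\end{Lem}

\begin{proof}
(1) A divisor of $P$ that meets $W$ contains a codimension one point of $W$, and $\varphi$ is an isomorphism over such a point.

(2) Let $\hat E$ be the exceptional divisor of $f$, and let $E$ be that of $\pi$.
By Lemma \ref{lem:ray}, $\hat E \cap W = E$ as sets.
The only polar divisor of $\eta$ on $P$ that can meet $W$ is $\hat E$.
So it is enough to show that $\eta$ is regular at the generic point of $E$.
Recall that $P$ is smooth along $W$.

We prove by induction on $j \ge 1$ that near each point of $W$ there is a regular section $\eta_j$ of $\mcT$ such that $\eta - \eta_j$, as a rational section of $\mcT$, vanishes to order at least $j$ along $W$.
For $j = 1$ take a local lift of $1$.

Given $\eta_j$, let $\theta$ be the restriction of $\eta - \eta_j$ to $W$ as a rational section of $\mcT(-jW)$.
It has poles only along $E$, and its polar part does not depend on the choice of $\eta_j$.
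If it has a pole of order $k \ge 1$, then its leading term is a nonzero global section of
\[
\mcT|_E \otimes \mcO_P(-jW)|_E \otimes \mcO_W(kE)|_E .
\]
Let $C$ be a line in a fiber of $E \to \pi(E)$.
By \eqref{eq:atiyah}, $\mcT|_C$ is filtered by line bundles of degree at most $2$.
We have $E \cdot C = -1$ and $W \cdot C = e(r-1)$.
So the twist has degree $-je(r-1) - k \le -3$ on $C$, and the bundle has no sections on $C$.
Such lines cover $E$, which is a contradiction.
Thus $\theta$ is regular, and adding a local lift of $\theta$ to $\eta_j$ gives $\eta_{j+1}$.

At the generic point of $E$, write $\eta = \xi/h$ with $\xi \in \mcT$ and with $h \in \mcO_P$ not divisible by $y$.
Then $\xi - h\eta_j \in y^j \mcT$ for all $j$.
Krull's intersection theorem gives $\xi \in h\mcT$.
\end{proof}

\begin{Lem} \label{lem:trivial}
If $P = \Proj \hat R$ in Lemma \ref{lem:proj} is conical, then $\hat R$ is a trivial extension.
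\end{Lem}

\begin{proof}
Every divisor of $P$ meets the ample divisor $X$, so $\eta$ is regular on the smooth locus of $P$.
It acts on the canonical bundle by the Lie derivative, and hence on its root $\mcO_P(-\hat A)$.
This defines a derivation $\partial$ of degree $0$ of $\hat R = R(P, \hat A)$, which preserves the ideal $(y)$.

Since $\eta$ induces the zero vector field on $X$, the induced derivation of $R$ acts on $R_m$ as multiplication by $m\phi$ for some $\phi \in \mbC(X)$.
As $R_m$ is finite dimensional, $\phi$ is constant.
After subtracting a multiple of the Euler derivation, we may assume that $\partial$ induces zero on $R$.
Now $\partial y \in \mbC y$ for reasons of degree, and the condition $\eta|_X = 1$ gives $\partial y = y$.
So $\partial$ acts on $y^j \hat R / y^{j+1} \hat R$ as multiplication by $j$.
The kernel of $\partial$ is therefore a graded subalgebra that maps isomorphically onto $R$.
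\end{proof}

\begin{proof}[Proof of Theorem \ref{mainrat}]
Suppose that $X$ is rational, and let $\hat R$ be any extension of weight $e$.
Let $W_0 \subset P_0$ be given by Theorem \ref{thm:res}.
By (R5) there is a chain of smooth projective varieties $W_0, W_1, \dots, W_l = \mbP^n$ in which each step is a blowup or a blowdown with smooth irreducible center.
Such a blowdown is the contraction of a $K$-negative extremal ray.
So Proposition \ref{prop:blowup} and Theorem \ref{thm:lift} give successive full ambient varieties $P_i$ of $W_i$.

By Lemma \ref{lem:Pn}, $P_l$ is conical.
By Lemma \ref{lem:back}, so are $P_{l-1}, \dots, P_0$ and finally $\Proj \hat R$.
By Lemma \ref{lem:trivial}, the extension is trivial.
\end{proof}

\section{Exclusion of Mori fiber structures} \label{sec:Mfs}

We consider the following condition on an ambient variety $P$ of $W$:
\begin{equation} \tag{$*$}
\text{every divisor over $P \setminus W$ has log discrepancy greater than $1/e$.}
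\end{equation}
It is preserved by modifications away from $W$, since they are crepant.
It is preserved by our blowups, by Proposition \ref{prop:blowup}(3).
It is preserved by the lifted divisorial contractions and flips, by Theorem \ref{thm:lift}(2).

\begin{Lem} \label{lem:mld}
Under the hypotheses of Theorem \ref{mainMfs}, $P = \Proj \hat R$ satisfies $(*)$.
\end{Lem}

\begin{proof}
Lift generators of $R$ to elements $x_i \in \hat R$ of degrees $a_i < e$.
Where $x_i \ne 0$, the divisor $a_i K_P$ is Cartier.
Since $P$ is klt, log discrepancies there are at least $1/a_i > 1/e$.
There is at most one point $o \in P$ at which all the $x_i$ vanish.
It does not lie on $X$, and $eK_P$ is Cartier at $o$.
So we must exclude a divisor $E$ with center $o$ and log discrepancy exactly $1/e$.

Suppose that $E$ exists.
For $0 \ne g \in \hat R_k$ put $v(g) = \ord_E (\dv g)$.
Near $o$ we have $K_P \sim -\hat A$, so $\dv g + kK_P$ is Cartier at $o$.
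Hence $v(g) \in k/e + \mbZ$.
In particular $v(x_i) \ge a_i/e$.
So $v \ge k/e$ on every form of degree $k$ in the $x_i$.

The extension is nontrivial, so some form $\Phi(x)$, of degree $k$ say, vanishes in $R$ but not in $\hat R$.
Write $\Phi(x) = y^j g$ with $j \ge 1$ and $g \notin (y)$.
Then $\deg g = k - je$ and $v(g) \ge k/e$.
Let $D$ be the divisor of a general form in the $x_i$ of large and divisible degree $m$.
These forms have no base point other than $o$.
For small rational $\delta > 0$, put
\[
\Delta = X + \delta \dv g + \frac{1 - \delta k}{m} D .
\]
The pair $(P, \Delta)$ is plt away from $o$.
It is not klt at $o$, because $\ord_E \Delta \ge 1/e$.
So its non-klt locus is the disconnected set $X \cup \{o\}$.
But $-(K_P + \Delta) \equiv \delta j e \hat A$ is ample, which contradicts (R4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainMfs}]
Start from Theorem \ref{thm:res}.
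Blow up smooth centers until the birational map to $X'$ becomes a morphism $W \to X'$, and lift these blowups by Proposition \ref{prop:blowup}.
Run a $K_W$-MMP with scaling over $X'$.
It ends with $X'$, because $X'$ is $\mbQ$-factorial and terminal.
Lift its steps, and then the contraction $X' \to S$, by Theorem \ref{thm:lift}.
We obtain an ambient variety $P'$ of $X'$ and a morphism $P' \to S$ extending $X' \to S$, such that $X'$ is ample over $S$.
By Lemma \ref{lem:mld} and the remarks before it, $P'$ satisfies $(*)$.

Let $V \supset F$ be a general fiber of $P' \to S$.
By generic smoothness on a log resolution, the pair $(V,F)$ satisfies conditions (1) and (2) of Definition \ref{def:amb}, as well as $(*)$.
Put $B = -(K_V + F)$.
Then $eB \sim F$ is ample and $B|_F = -K_F$.
For each $m$ there is an exact sequence
\[
0 \to \mcO_V((m-e)B) \to \mcO_V(mB) \to \mcO_F(-mK_F) \to 0 .
\]
Indeed, the cokernel of the first map is Cohen--Macaulay by (R2), and it agrees with $\mcO_F(-mK_F)$ in codimension one on $F$.
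By (R2) and Serre duality, $H^1(V, \mcO_V(mB)) = 0$ for all $m \in \mbZ$.
So $R(V,B)$ is an extension of weight $e$ of $R(F, -K_F)$.

Suppose that it is trivial.
Then $V \setminus F$ is the affine cone $\Spec R(F, -eK_F)$.
The zero section $E \cong F$ of $\Spec_F \bigoplus_{m \ge 0} \mcO_F(-meK_F)$ is a divisor over the vertex.
It satisfies $(K + E)|_E = K_F$ and $E|_E = eK_F$.
So its log discrepancy is $1/e$, contrary to $(*)$.

Finally, an extension of weight $e$ agrees with the original ring in degrees less than $e$.
So relations of degree less than $e$ continue to hold among arbitrary homogeneous lifts of the generators.
If these relations defined $R(F, -K_F)$, the extension would have a section.
\end{proof}

\section{Complete intersections and Pfaffians} \label{sec:ex}

\subsection{Complete intersections}

\begin{proof}[Proof of Theorem \ref{mainWCI} for complete intersections]
We have $R(X, -K_X) = \mbC[x]/(F_1, \dots, F_c)$, where the $F_j$ form a regular sequence.
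After eliminating variables, we may assume that no $F_j$ has a linear term.
We have $c \ge 1$, since $X$ has index one.
Let $d = \deg F_c$ be the largest degree.
A variable of degree at least $d$ would occur in no equation, and the affine cone would be singular along its axis.
So all the variables have degree less than $d$, and in particular $d \ge 2$.

The ring $\hat R = \mbC[x]/(F_1, \dots, F_{c-1})$, with $y = F_c$, is an extension of weight $d$.
A section would have to send each $x_i$ to $x_i$, which is impossible since $F_c \ne 0$ in $\hat R$.
So Theorems \ref{mainrat} and \ref{mainMfs} both apply, with $e = d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
A relative MMP turns a fibration into rational curves or surfaces into a Mori fiber space whose general fiber $F$ has at most the same dimension.
Then $F$ is a conic or a smooth del Pezzo surface.
Table \ref{table} gives the well-known degrees of the relations of $R(F, -K_F)$.
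By Theorem \ref{mainMfs}, $d$ is at most this degree.
This proves (1) and (2).

By \cite{Birkar}, there is an integer $r = r(k)$ such that $-rK_F$ is Cartier and base point free for every Fano variety $F$ of dimension at most $k$.
The ring $R_F = R(F, -K_F)$ is Gorenstein with canonical module $R_F(-1)$.
It is therefore free over a polynomial ring generated by $\dim F + 1$ elements of degree $r$, with a basis in degrees less than $(k+1)r$.
The multiplication table of this basis is a presentation with relations of degree less than $2(k+1)r$.
This proves (3), with $d(k) = 2(k+1)r$.

A complete intersection $X'$ as in Theorem \ref{mainWCI} has Picard number one, so it is a Mori fiber space over a point.
If it is birational to $X$ and its largest degree is $d'$, then Theorem \ref{mainMfs} gives $d' \ge d$.
By symmetry $d' = d$, which is (4).
\end{proof}

\begin{table}[h]
\caption{Fibers, relations, and threefolds attaining the bound}
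\label{table}
\begin{tabular}{l|c|l}
General fiber $F$ & Degree of relations & Example \\
\hline
conic & $2$ & $X_{2,2,2} \subset \mbP^6$ \\
del Pezzo of degree $\ge 4$ & $2$ & \\
del Pezzo of degree $3$ & $3$ & $X_{3,3} \subset \mbP(1,1,1,1,1,2)$ \\
del Pezzo of degree $2$ & $4$ & $X_{4,4} \subset \mbP(1,1,1,1,2,3)$ \\
del Pezzo of degree $1$ & $6$ & $X_{6,6} \subset \mbP(1,1,1,2,3,5)$
\end{tabular}
\end{table}

\begin{Rem}
Each threefold in Table \ref{table} is birational to a fibration with the indicated fiber.
The last three are the families No.~$2$, $4$ and $11$ of \cite{O1}.
The links $X_{d_1,d_2} \ratmap X'_d$ constructed in \cite{O1}, where $d_1 < d_2$, all end in a hypersurface of degree $d = d_2$.
So Theorem \ref{mainMfs} is also sharp when $S$ is a point.
\end{Rem}

\subsection{Pfaffians}

\begin{proof}[Proof of Theorem \ref{mainWCI} for Pfaffians]
Let the variables have degrees $a_1, \dots, a_N$, where $N = \dim X + 4 \ge 7$.
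Let $M = (m_{ij})$ be the matrix, with $m_{ij}$ homogeneous of degree $b_i + b_j$, and put $b = \sum b_i$.
If some entry is a nonzero constant, then $X$ is a complete intersection.
So we may assume that the Buchsbaum--Eisenbud resolution \cite{BE}, whose middle map is $M$, is minimal.
Its last term has degree $2b$, so $\sum a_i = 2b + 1$.

We claim that the linear parts of the entries $m_{ij}$ with $i < j$ and $b_i + b_j \ge 2$ are linearly dependent.
Otherwise there would be distinct variables of the same degrees as these entries, and then
\[
2b + 1 - N = \sum (a_i - 1) \ge \sum_{i<j} (b_i + b_j - 1) = 4b - 10 .
\]
This gives $2b \le 11 - N \le 4$, whereas $2b + 1 \ge N \ge 7$.

So for some $e \ge 2$ there is a linear relation among the linear parts of the entries of degree $e$, in which some $m_{pq}$ occurs.
Let $y$ be a new variable of degree $e$, and define the skew-symmetric matrix $\hat M$ by replacing $m_{pq}$ with $m_{pq} + y$.
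Its Pfaffians define a ring $\hat R$ with $\hat R/(y) = R$.
They again have codimension $3$, so $\hat R$ is Cohen--Macaulay by \cite{BE}, and $y$ is a nonzerodivisor.

If this extension were trivial, a graded change of variables $x_i \mapsto x_i + yh_i$ would take the Pfaffian ideal of $M$ in $\mbC[x,y]$ to that of $\hat M$.
By uniqueness of minimal resolutions, the linear parts of the entries of $M$ and of $\hat M$ would span spaces of the same dimension.
But the second space is the sum of the first and $\mbC y$.
So the extension is nontrivial, and Theorem \ref{mainrat} applies.
\end{proof}

\begin{Cor}
Let $X$ be a Pfaffian threefold as in Theorem \ref{mainWCI}.
Suppose that $M$ has an entry whose degree is at least $7$ and is larger than every weight.
Then $X$ is not birational to a Mori fiber space over a base of positive dimension.
\end{Cor}

\begin{proof}
We may take $M$ to be minimal as above, that is, $X$ is not a complete intersection.
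The entry has no linear part, so adding $y$ to it gives a nontrivial extension.
Apply Theorem \ref{mainMfs} and Table \ref{table}.
\end{proof}

Here, as usual, a Pfaffian threefold means one whose matrix has no nonzero constant entry.

\subsection{Higher index and sharpness}

\begin{Ex}
Let $X = (F = 0) \subset \mbP^{n+1}$ be a smooth Fano hypersurface of degree $d$ and index $\iota = n + 2 - d$.
If $d \ge 2\iota$, then $F - y x_0^{d - 2\iota}$ defines an extension of weight $2$.
It is nontrivial, because the linear forms lift uniquely and $F$ does not vanish in it.
So Theorem \ref{mainrat} applies to every smooth member when $d \ge 2(n+2)/3$.
This is essentially the range that Koll\'ar \cite{Ko} obtained for very general members.
\end{Ex}

\begin{Ex} \label{ex:sharp}
The following quasismooth threefolds are rational.
Each has a nontrivial extension, in the evident wider sense, obtained by omitting an equation.
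\begin{enumerate}
\item For $X_{2,2} \subset \mbP^5$, the weight is $1$.
\item For $(z_0 z_1 = f_4(x_0,x_1,x_2)) \subset \mbP(1,1,1,2,2)$, which is terminal, the weight is $4/3$.
\item For $(z_0 z_1 = f_6(x_0,x_1,x_2)) \subset \mbP(1,1,1,3,3)$, the weight is $2$, but the two singular points are canonical and not terminal.
\end{enumerate}
\end{Ex}

\end{document}
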